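\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\A{\mathbb A}\def\G{\mathbb G}\def\PP{\mathbb P}\def\cO{\mathcal O}
\newcommand{\Dol}{\mathrm M^{\mathrm{Dol}}_{n,d}}
\newcommand{\dR}{\mathrm M^{\mathrm{dR}}_{n,d}}
\newcommand{\Hdg}{\mathrm M^{\mathrm{Hdg}}_{n,d}}
\newcommand{\ls}{(\!(s)\!)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}

\title[An algebraic non-abelian Hodge correspondence]{An algebraic non-abelian Hodge correspondence for the moduli space of Higgs bundles on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

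\begin{document}

\begin{abstract}
We compare the moduli spaces of Higgs bundles and of connections of coprime rank and degree on a curve as algebraic varieties. Over an algebraically closed field of characteristic zero, we show that the Deligne--Simpson family joining them becomes a product with the affine line after passing to a torsor under a vector bundle. In particular, a single smooth affine variety is an affine space bundle over both moduli spaces. We deduce this from an algebraic version of Thom's isotopy lemma.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Moduli of Higgs bundles and connections and their invariants}

Let $C$ be a smooth projective connected curve of genus $g\geq 2$ over an algebraically closed field of characteristic zero, and let $n\geq1$ and $d$ be coprime. The moduli space $\Dol$ of stable Higgs bundles and the moduli space $\dR$ of logarithmic connections are the fibres over $0$ and $1$ of the Deligne--Simpson family $t:\Hdg\to\A^1$. Over the complex numbers, the non-abelian Hodge correspondence of Hitchin, Donaldson, Corlette and Simpson trivialises this family topologically \cite{Hitchin,Simpson,HT}. This trivialisation comes from solving partial differential equations and it cannot be made algebraic, since $\Dol$ contains projective curves while $\dR$ is Stein.

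Nevertheless, the two spaces share many algebraic invariants. Fedorov, Soibelman and Soibelman \cite{FSS} proved that the analogous stacks in degree zero have the same motivic class, and de Cataldo and Zhang \cite{dCZ} compared cohomology rings in positive characteristic. Hoskins and Pepin Lehalleur \cite[Theorem 1.2]{HPL} proved that $\Dol$ and $\dR$ have isomorphic integral Voevodsky motives and Chow rings. Their proof matches the Bia{\l}ynicki-Birula strata of the two spaces one at a time.

This leaves open whether an algebraic relation between the varieties themselves lies behind these coincidences. In rank one there is such a relation: both spaces are affine space bundles over the Jacobian, so their fibre product is an affine space bundle over each. In higher rank, this construction only works over the locus where the underlying vector bundle is stable.

\subsection{Our results}

Our main result is that the relation seen in rank one holds for the whole moduli spaces in every rank. By an \emph{affine bundle} we mean a Zariski locally trivial fibration in affine spaces. A \emph{Jouanolou device} is an affine bundle with affine total space. Every quasi-projective variety has one which is a torsor under a vector bundle \cite{Jou}.

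\begin{thm}\label{thm main}
Let $\mathcal W\to\Hdg$ be a Jouanolou device and let $\mathcal W_0$ be its fibre over $t=0$. For $N\gg0$, there is an isomorphism of varieties over $\A^1$
\[ \mathcal W\times\A^N\ \simeq\ (\mathcal W_0\times\A^N)\times\A^1 .\]
In particular, there is a smooth affine variety $W$ with morphisms
\[ \Dol\longleftarrow W\longrightarrow\dR \]
which are both torsors under vector bundles.
\end{thm}

We call a family with this property \emph{stably constant}. Affine bundles are $\A^1$-weak equivalences, so over our base field Theorem \ref{thm main} recovers the motivic correspondence of \cite{HPL} and explains it geometrically. The theorem itself asserts an isomorphism of coordinate rings, and it belongs with the cancellation problems of affine geometry (see \cite{ADWW} for a recent account). It is not a formal consequence of the motivic argument: in Example \ref{ex counter} we give a family to which \cite[Theorem B.1]{HPL} applies but whose fibres have no common affine bundle. Our isomorphism is not canonical and we give no bound for $N$.

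The additional input is the following strong form of rationality. From now on $k$ is any field of characteristic zero.

\begin{defn}\label{def lin}
A \emph{linear parametrisation} of a smooth connected quasi-projective variety $U$ is a composite
\[ \A^N\setminus\Sigma\stackrel{\rho}{\longrightarrow}U'\subset\PP(\mathcal V\oplus\cO)\longrightarrow U, \]
where $\Sigma$ is closed of codimension at least $2$, $\mathcal V$ is a vector bundle on $U$ (possibly zero), $U'$ is open and $\rho$ is an affine bundle.
\end{defn}

Our second main result is an algebraic form of Thom's isotopy lemma.

\begin{thm}\label{thm isotopy}
Let $X$ be a quasi-projective variety and $t:X\to\A^1$ a smooth morphism with connected zero fibre $X_0$. Let $\emptyset=U_0\subset U_1\subset\dots\subset U_r=X$ be open subsets such that each $U_j\setminus U_{j-1}$ is an affine bundle over $F_j\times\A^1$, compatibly with $t$, for a smooth quasi-projective variety $F_j$. If $X_0$ has a linear parametrisation with image in $U_1$, then $X$ is stably constant.
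\end{thm}

No assumption is made on how the strata fit together. The theorem applies to semi-projective $\G_m$-actions (Corollary \ref{cor semiproj}). Besides Theorem \ref{thm main}, it shows that the product of the Calogero--Moser space with an affine space is an affine bundle over the Hilbert scheme of points of the plane (Example \ref{ex CM}).

Let us outline the proof. We add the strata one at a time. By introducing extra variables, we replace a stratum of codimension $c$ by a succession of $c$ divisors (Proposition \ref{prop codim}). So suppose that $X$ is trivialised away from a divisor $\{s=0\}$ and on its formal neighbourhood. The two trivialisations differ by an isotopy of the punctured formal neighbourhood inside the open part $U$ of the zero fibre, that is, by a point of $U$ with values in a ring $R[t]\ls$. If this isotopy is induced by automorphisms, we can correct the first trivialisation and extend it across the divisor (Proposition \ref{prop glue}).

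We say that two points of $U$ are \emph{elementarily equivalent} if, on the product of a Jouanolou device with an affine space, one is carried to the other by a member of a family of automorphisms which is parametrised by an affine space and contains the identity (Definition \ref{def elem}). Most of the work goes into the following non-linear analogue of Lindel's theorem on the Bass--Quillen conjecture.

\begin{thm}\label{thm elem}
Suppose that $U$ has a linear parametrisation and let $R$ be a smooth $k$-algebra. Then every point of $U(R[t])$ or of $U(R[t]\ls)$ is elementarily equivalent to its value at $t=0$.
\end{thm}

The main device in its proof is a system of charts, built from resultants, in which the intersections of a path with the boundary of $U'$ become linear conditions (\S\ref{sec charts}).

We use several ideas from earlier work. Extending an isomorphism across a divisor by rescaling auxiliary variables goes back to Asanuma \cite{Asanuma}, and the analogy between affine modifications and handle attachments is discussed in \cite{ADWW}. The patching arguments of \S\ref{sec elem} follow Quillen \cite{Quillen}, Suslin \cite{Suslin}, and Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The flexibility of $\A^N\setminus\Sigma$ is due to Gromov and Winkelmann (see \cite{FKZ}). Approximating isotopies by automorphisms is the theme of Anders\'en--Lempert theory \cite{FR}.

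\medskip\noindent\textbf{Notation and conventions.}

\noindent
Varieties are quasi-projective and need not be connected. We write $X[1/f]$ for the locus where $f\neq0$, and $\PP(\mathcal V)$ for the bundle of lines in $\mathcal V$. An open subset is \emph{big} if its complement has codimension at least $2$. The letter $K$ denotes a field extension of $k$. We use the following facts throughout.
\begin{itemize}
\item[(F1)] An affine bundle over an affine scheme is isomorphic to a vector bundle, with any given section as zero section \cite{BCW}. If $E$ is a vector bundle over a smooth affine variety, every vector bundle on $E$ is pulled back from the base \cite{Lindel}. Hence points with values in any ring lift along affine bundles, and composites of affine bundles over smooth varieties are affine bundles.
\item[(F2)] A vector bundle on an affine open subset of a smooth affine variety extends to the whole variety after adding a trivial bundle, because restriction is surjective on $K_0$.
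\end{itemize}

\section{The Deligne--Simpson family and its open stratum}

\subsection{Semi-projective families}

A $\G_m$-action on a smooth variety $X$ is \emph{semi-projective} if the fixed locus is projective and every orbit has a limit at $0$. A \emph{semi-projective family} is such an $X$ with a smooth morphism $t:X\to\A^1$ which is homogeneous of positive weight. By the theorem of Bia{\l}ynicki-Birula (see \cite[Theorem A.2]{HPL}), the attracting set $X_i^+$ of each fixed component $F_i$ is an affine bundle over $F_i$, and these sets are the successive differences of a filtration of $X$ by open subsets.

\begin{lemma}\label{lemma BB}
In a semi-projective family, each $X_i^+\to F_i\times\A^1$ is an affine bundle.
\end{lemma}
\begin{proof}
Locally on $F_i$, the coordinate ring of $X_i^+$ is a polynomial ring on any homogeneous lifts of a homogeneous basis of the conormal bundle of $F_i$ in $X_i^+$. This conormal bundle is the positive weight part of $\Omega_X|_{F_i}$, of which $dt$ is a nowhere vanishing homogeneous section. So we can take $t$ as one of the coordinates.
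\end{proof}

\subsection{Moduli of $t$-connections}\label{sec moduli}

In the rest of this section $k$ is algebraically closed. Fix $o\in C(k)$. The variety $\Hdg$ parametrises stable pairs $(E,\nabla)$, where $E$ has rank $n$ and degree $d$ and $\nabla$ is a logarithmic $t$-connection with residue $-t\frac dn\mathrm{Id}$ at $o$. The scaling action makes it a semi-projective family (see \cite{Simpson,HT} and \cite[\S4]{HPL}). Its zero fibre $\Dol$ is irreducible \cite{Nitsure} and carries a universal bundle.

Let $S=\Pic^d(C)$. The morphism $\det:\Hdg\to S$ is $\G_m$-invariant. If $(L_0,\nabla_0)$ is a line bundle with connection, tensoring with $(L_0,t\nabla_0)$ is an automorphism of $\Hdg$ over $\A^1$ which covers translation by $L_0^{\otimes n}$. These translations act transitively on $S(k)$.

Let $X$ be the generic fibre of $\det$, a variety over $k(S)$, and let $L$ be the generic line bundle of degree $d$. Both $X$ and $X_0$ are smooth, $X_0$ is connected, and the action on $X$ is semi-projective. The critical locus of $t$ is closed, invariant and disjoint from $X_0$, so it is empty. Thus $X$ is a semi-projective family over $k(S)$. The open stratum of $X_0$ is the locus where $E$ is stable. It is a vector bundle over the moduli space $\mathcal N$ of stable bundles with determinant $L$.

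\subsection{A linear parametrisation}

We use the classical description of bundles as extensions of a line bundle by a trivial bundle.

\begin{prop}\label{prop param}
The variety $X_0$ has a linear parametrisation with image in its open stratum.
\end{prop}
\begin{proof}
If $n=1$, then $X_0$ is an affine space, so let $n\geq2$. Choose $m$ so large that $H^1(E(mo))=0$ for all points of $X_0$, and that $L'=L(nmo)$ satisfies $H^1(L')=0$ and $h^0(L')>g(n-1)$. Let $\mathcal V$ be the vector bundle on $X_0$ with fibres $H^0(E(mo))^{n-1}$. Let $P\subset\PP(\mathcal V|_{\mathcal N})$ be the open subset where $\cO^{n-1}\to E(mo)$ is a subbundle. The quotient is then isomorphic to $L'$. Hence $P$ is the open subset of $\PP(\Ext^1(L',\cO^{n-1}))$ of extensions whose middle term $E'$ is stable.

We claim that $P$ is big in this projective space. If $H^1(E')\neq0$, the extension class annihilates $\omega\cdot H^0(L')$ under Serre duality for some non-zero $\omega\in H^0(\omega_C)^{n-1}$. This locus has codimension at least $h^0(L')-g(n-1)+1\geq2$. Its complement in $\Ext^1(L',\cO^{n-1})$ is open in a vector bundle over the stack of bundles with determinant $L'$ and vanishing $H^1$. In this stack, the Harder--Narasimhan stratum of a non-trivial type $(n_i,d_i)$ has codimension
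\[ \sum_{i<j}\bigl(n_in_j(g-1)+n_jd_i-n_id_j\bigr)\geq g\geq 2 \]
by \cite[\S7]{AB}. This proves the claim.

Removing a hyperplane from $P$ gives a big open subset $\Omega$ of an affine space. Over the open stratum, $\PP(\mathcal V)$ is pulled back from $\mathcal N$, so the preimage of $\Omega$ there is a vector bundle over $\Omega$. Let $U'$ be its preimage under the line bundle $\PP(\mathcal V\oplus\cO)\setminus\PP(\cO)\to\PP(\mathcal V)$. As $\Pic(\Omega)=0$, this is again a vector bundle over $\Omega$. As $\Omega$ is quasi-affine, there is a surjection of vector bundles $\rho:\Omega\times\A^a\to U'$, and $\rho$ is an affine bundle.
\end{proof}

\section{Stably constant families and gluing along a divisor}

\subsection{Stably constant families}

\begin{defn}
A smooth morphism $X\to\A^1$ is \emph{stably constant} if some Jouanolou device of $X$ is isomorphic over $\A^1$ to a product $J\times\A^1$. Given $X\to S$, it is stably constant \emph{over $S$} if moreover $J\times\A^1\to S$ factors through $J$.
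\end{defn}

\begin{lemma}\label{lemma any device}
If $X$ is stably constant (over $S$) and $W$ is any Jouanolou device of $X$, then $W\times\A^N\simeq(W_0\times\A^N)\times\A^1$ over $\A^1$ (and $S$) for $N\gg0$. An affine bundle over $X$ is stably constant if and only if $X$ is.
\end{lemma}
\begin{proof}
The vector bundle $W\times_X(J\times\A^1)\to W$ is a quotient of a trivial one. So $W\times\A^N$ is an affine bundle over $J\times\A^1$, and it is pulled back from $J$ by (F1). The second statement follows.
\end{proof}

\begin{lemma}\label{lemma local}
Let $X\to S$ be a dominant morphism of smooth connected varieties and let $X\to\A^1$ be smooth. If $S$ is covered by open subsets $S_i$ such that $X\times_SS_i$ is stably constant over $S_i$, then $X$ is stably constant.
\end{lemma}
\begin{proof}
This is Quillen's argument. By Lemma \ref{lemma any device}, we may pull back to a Jouanolou device $\Spec R$ of $S$ and replace $X$ by a Jouanolou device. So assume that $X$ is affine and that there are trivialisations $\alpha_t:X_0[1/f]\to X_t[1/f]$ over $R[1/f][t]$, for non-zero elements $f$ generating the unit ideal of $R$. Here $X_b$ denotes the pullback along $t\mapsto b$. The set
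\[ I=\{b\in R: X_{t+bv}\simeq X_t\text{ over }R[t,v]\} \]
is an ideal. In coordinates on $X$, the map $\alpha_{t+v}\alpha_t^{-1}$ and its inverse have the form $z\mapsto z+vP(z,t,v)$ with coefficients in $R[1/f]$. Replacing $v$ by $f^Mv$ clears the denominators, so $f^M\in I$. Hence $1\in I$, and we conclude by setting $t=0$.
\end{proof}

\subsection{Gluing along a divisor}

\begin{defn}
A morphism $f:V\to W$ of smooth affine varieties is \emph{stably open} if it extends from the zero section of a vector bundle $E\to V$ to a morphism $E\to W$ which is a composite of affine bundles and open immersions of affine varieties. It is a \emph{stable isomorphism} if $E\to W$ can be taken to be an affine bundle. Over $\A^1$, all maps are required to commute with $t$.
\end{defn}

\begin{prop}\label{prop glue}
Let $f:V\to W$ be a morphism of smooth affine varieties and let $Y\subset W$ be an effective Cartier divisor. Suppose that $f^{-1}(Y)$ is a Cartier divisor and maps isomorphically to $Y$. If $f$ is stably open over $W\setminus Y$, then $f$ is stably open. The same holds for stable isomorphisms, over $k$ or over $\A^1$.
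\end{prop}
\begin{proof}
Write $V^\circ$ and $W^\circ$ for the complements of the divisors. By (F2), after adding trivial bundles we have vector bundles $E$ on $V$ and $F^\circ$ on $W^\circ$, and an open immersion $\Phi:E|_{V^\circ}\to F^\circ$ whose restriction $j$ to the zero section lifts $f$. In the case of a stable isomorphism, $\Phi$ is an isomorphism.

The map $f$ identifies the completions of $\cO(V)$ and $\cO(W)$ along the divisors. Call this ring $\hat A$, and put $\hat A^\circ=\hat A\otimes_{\cO(W)}\cO(W^\circ)$. Over $\hat A^\circ$, we can view $j$ as a section of $F^\circ$, and its normal bundle is $F^\circ$. So the derivative of $\Phi$ induces an isomorphism $h:E\otimes\hat A^\circ\to F^\circ\otimes\hat A^\circ$. By formal gluing \cite{BL}, $F^\circ$ extends to a vector bundle $F$ on $W$ with $F\otimes\hat A=h(E\otimes\hat A)$. For $m>0$, choose a section $j_m$ of $F^\circ$ over $W^\circ$ with $j-j_m\in F(-mY)\otimes\hat A$. Let $\Phi_m$ be $\Phi$ followed by translation by $-j_m$. We claim that for $m\gg0$ it extends to a morphism of total spaces $E(-mY)\to F(-mY)$ which is an isomorphism over $Y$.

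This can be checked on completions, locally on $Y$. Choose an equation $s$ of $Y$, \'etale coordinates $z$ on $W$, and linear coordinates on $E$ and $F$, all given by global functions. Then
\[ \Phi(z,y)=\bigl(z+P(z,y),\ j(z)+Q(z,y)\bigr), \]
where $P$ and $Q$ are polynomials in $y$ without constant term. If $P_1$ and $Q_1$ are their linear parts, then $h=Q_1-dj\circ P_1$. Let $c$ bound the pole orders of $P$, $Q$ and $j$, and hence of every $j_m$. Substitute $y=s^my'$ with $m\geq3c+3$. The first component of $\Phi_m$ is congruent to $z$ modulo $s^{m-c}$. By Taylor's formula and the congruence $dj_m\equiv dj \bmod s^{m-1}$, the second component is
\[ j(z)+Q-j_m(z+P)\ \equiv\ (j-j_m)(z)+s^mh(y') \mod s^{m+1}. \]
After division by $s^m$, this is an affine linear isomorphism modulo $s$. This proves the claim.

The extension of $\Phi_m$ is \'etale along the divisor, an isomorphism on it, and an open immersion away from it. So it is an open immersion, and it is surjective if $\Phi$ is.
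\end{proof}

\section{Elementary equivalence}\label{sec elem}

\subsection{Definition and functoriality}

\begin{defn}\label{def elem}
Let $J$ be a smooth affine variety. A \emph{family} on $J$ is an automorphism $\Phi$ of $J\times\A^m\times\A^l$ over $\A^l$, for some $m$ and $l$, with $\Phi(0)=\mathrm{id}$. For a $k$-algebra $A$ and $a\in A^l$, we view $\Phi(a)$ as an $A$-automorphism of $J\times\A^{m'}$ for all $m'\geq m$. These automorphisms form a group $G(A)$, which contains the translations of the factors $\A^m$. Points $x,y\in J(A)$ are \emph{elementarily equivalent}, written $x\sim y$, if $(x,0)$ and $(y,0)$ lie in the same orbit of $G(A)$.
\end{defn}

We usually write $x$ for $(x,0)$. Ring homomorphisms preserve equivalence.

\begin{lemma}\label{lemma vb}
Let $E\to J$ be a vector bundle. Two points of $E(A)$ are equivalent if and only if their images in $J(A)$ are.
\end{lemma}
\begin{proof}
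By (F1), every family on $J$ lifts to a family on $E$ which is linear on the fibres. Translations by global sections act transitively on the fibres. This proves the `if' part. For the converse, apply the `if' part to a surjection $J\times\A^m\to E$.
\end{proof}

For any smooth variety $U$, we call two points of $U(A)$ equivalent if their lifts to a Jouanolou device are. Applying Lemma \ref{lemma vb} to the fibre product of two devices shows that this is independent of all choices. Thus affine bundles preserve and reflect equivalence. We say that $U$ is \emph{transitive over $A$} if $U(A)$ is a single equivalence class.

\begin{lemma}\label{lemma funct}
Open immersions preserve equivalence, and hence so do stably open morphisms. If $x\sim y$ in $\PP(\mathcal V)(A)$ and $x^*\cO(1)$ is trivial, then the images of $x$ and $y$ in the base are equivalent.
\end{lemma}
\begin{proof}
First consider $J[1/s]\subset J$ with $J$ affine. A family $\Phi$ on $J[1/s]$ preserves $s$, since units on $J[1/s]\times\A^m\times\A^l$ are constant along $\A^l$. So $(x,a)\mapsto\Phi(s(x)^Ma)x$ is again a family. For $M\gg0$, both it and its inverse extend to $J\times\A^m$. As $s(x)$ is a unit for $x\in J[1/s](A)$, this case follows.

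For a general $U_1\subset U_2$, let $J$ be a Jouanolou device of $U_2$ and let $g_1,\dots,g_b\in\cO(J)$ define the preimage of $U_2\setminus U_1$. Put $s=\sum y_ig_i$ on $J\times\A^b$. Then $(J\times\A^b)[1/s]$ is an affine bundle over $U_1\times\G_m$. We apply the first case to lifts of $(x,1)$ and $(y,1)$.

Finally, let $J$ be a Jouanolou device of $\PP(\mathcal V)$. Families on $J$ lift linearly to $\cO(-1)$, and so to the complement of its zero section, which is a Jouanolou device of $\mathcal V\setminus0$. Thus $x$ and $y$ have equivalent lifts to $\mathcal V\setminus0$, which is open in $\mathcal V$.
\end{proof}

\subsection{Patching}

\begin{lemma}\label{lemma dilation}
For every family $\Phi$ there is an integer $M$ with the following property. If $R$ is a domain, $0\neq f\in R$, $b\in f^{-1}R^l$ and $b'\in f^MR^l$, then $\Phi(b+b')\Phi(b)^{-1}$ comes from $G(R)$.
\end{lemma}
\begin{proof}
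This automorphism and its inverse have the form $z\mapsto z+\sum b'_iP_i(z,b,b')$ for fixed polynomials $P_i$. Let $M$ bound their degrees in $b$. The substitution $b=a/w$, $b'=w^Ma'$ then defines a family with parameters $(a,w,a')$.
\end{proof}

Fix a closed embedding of $J$ in an affine space and equations for it, so that we can speak of pole orders and congruences for points of $J(R\ls)$.

\begin{lemma}\label{lemma Newton}
Suppose that $J$ is transitive over every field $K$, and fix $c$. For $\kappa\gg0$ there is an integer $M$ such that the following hold for every $k$-algebra $R$.
\begin{enumerate}
\item[(i)] Two points of $J(R\ls)$ with poles of order at most $c$ which are congruent modulo $s^\kappa$ are equivalent.
\item[(ii)] A vector over $R\ls$ with poles of order at most $c$ which satisfies the equations of $J$ modulo $s^M$ is congruent modulo $s^\kappa$ to a point of $J(R\ls)$.
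\end{enumerate}
\end{lemma}
\begin{proof}
Let $x$ be a point of $J$. Over a large field it is equivalent to a generic point, so for some family $\Phi$ the map $a\mapsto\Phi(a)x$ to $J\times\A^m$ is dominant. It is therefore smooth at some $a_0\in k^l$, and the family $\Phi(a_0)^{-1}\Phi(a_0+a)$ has the same property at $a=0$. Composing finitely many such families, we find one for which $\sigma(x,a)=\pr_J\Phi(a)x$ has $\partial_a\sigma(x,0)$ surjective onto $T_xJ$ for all $x$.

Choose a matrix $B$ over $\cO(J)$ such that $\partial_a\sigma(x,0)B(x)$ is a projector onto $T_xJ$. For (i), we solve $\sigma(x,a)=y$ by iterating $a\mapsto a+B(x)\epsilon$ from $a=0$, where $\epsilon=y-\sigma(x,a)$. The difference of two points of $J$ is tangent to $J$ up to quadratic terms, so the new error lies in the ideal generated by the products $a_i\epsilon_j$ and $\epsilon_i\epsilon_j$. For (ii), smoothness gives a polynomial self-map of the ambient space which is the identity modulo the ideal $I$ of $J$ and pulls $I$ back into $I^2$, and we iterate it. Only fixed polynomials over $k$ occur in either iteration. So both converge once the initial error is small in terms of $c$ alone.
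\end{proof}

In the next two statements, $\Lambda$ is one of the functors $R\mapsto R$ and $R\mapsto R\ls$. In the second case we assume that $J$ is transitive over every field.

\begin{lemma}\label{lemma Quillen}
Let $R$ be a domain and $\gamma\in J(\Lambda(R[u]))$. If $\gamma\sim\gamma(0)$ over $\Lambda(R[1/f][u])$ for a set of elements $f$ generating the unit ideal, then $\gamma\sim\gamma(0)$.
\end{lemma}
\begin{proof}
The elements $b\in R$ with $\gamma(u+bv)\sim\gamma(u)$ over $\Lambda(R[u,v])$ form an ideal. It suffices to show that it contains a power of each $f$. Write $\gamma(u)=\Phi(a(u))\gamma(0)$ after inverting $f$. Then
\[ \gamma(u+f^Mv)=\Phi(a(u+f^Mv))\,\Phi(a(u))^{-1}\gamma(u). \]
For the first functor we conclude by Lemma \ref{lemma dilation}. For the second, we first truncate $a$ to a Laurent polynomial in $s$. The equality then holds modulo an arbitrarily high power of $s$, with bounded pole orders, uniformly in $M$. We conclude by Lemma \ref{lemma dilation} and Lemma \ref{lemma Newton}(i).
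\end{proof}

\begin{prop}\label{prop CTO}
Suppose that $J(k)\neq\emptyset$ and that $J$ is transitive over $\Lambda(K[z_1,\dots,z_r])$ for all $K$ and $r\geq0$. If $R$ is smooth over some field $K$, then every $\gamma\in J(\Lambda(R[u]))$ is equivalent to $\gamma(0)$.
\end{prop}
\begin{proof}
We may assume that $R$ is a domain. Fix $x_0\in J(k)$ and write $z=(z_1,\dots,z_r)$. By Lemma \ref{lemma Quillen}, it suffices to show that every $\gamma\in J(\Lambda(R[z]))$ is equivalent to $x_0$ near each closed point of $\Spec R$. We prove this for all $r$ by induction on $\dim R$. The case of dimension zero is the hypothesis.

By hypothesis $\gamma\sim x_0$ at the generic point of $\Spec R$. Hence this holds over a dense open subset; for the second functor, truncate the parameters and use Lemma \ref{lemma Newton}(i). We now apply Gabber's presentation lemma \cite[Theorem 3.1.1]{CTHK} to a hypersurface containing the complement. After shrinking $\Spec R$ around the given point, it provides a smooth domain $R_0$ of smaller dimension, an \'etale map $R_0[w]\to R$ and a non-zero $f\in R_0[w]$, such that $R_0[w]/f\simeq R/f$ and $\gamma=\Phi(a)x_0$ over $\Lambda(R[1/f][z])$. Put $A=R_0[w,z]$ and $A'=R[z]$. Then $A'=A+f^MA'$ for all $M$, and $A=A'\cap A[1/f]$.

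Consider the first functor. Replacing $f$ by a power, we write $a=b+b'$ with $b\in f^{-1}A^l$ and $b'\in f^MA'^l$. By Lemma \ref{lemma dilation}, $\Psi=\Phi(a)\Phi(b)^{-1}$ lies in $G(A')$. So $\Psi^{-1}\gamma=\Phi(b)x_0$ has coordinates in $A'\cap A[1/f]=A$.

For the second functor, do the same with a truncation of $a$, decomposing each coefficient. The pole orders are bounded independently of the truncation. So $\Psi^{-1}\gamma\equiv\Phi(b)x_0$ modulo an arbitrarily high power of $s$, and up to this order its coefficients lie in $A$. By both parts of Lemma \ref{lemma Newton}, it is equivalent to a point over $A\ls$.

In either case $\gamma$ is equivalent to a point of $J(\Lambda(R_0[w,z]))$, to which the induction hypothesis applies.
\end{proof}

\section{Homotopies in linearly parametrised varieties}

In this section we prove Theorem \ref{thm elem} by verifying the hypothesis of Proposition \ref{prop CTO}.

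\subsection{Models}\label{sec models}

Let $\Sigma\subset\A^N$ be closed of codimension at least $2$. Let $T$ be an affine space, $\Delta\in\cO(T)$ a non-constant polynomial, and $T^\circ\supset T[1/\Delta]$ a big open subset of $T$. Fix $m\geq1$ and a section of $(\cO[1/\Delta]/\Delta^m\cO)^N$ over $T^\circ$. Its local lifts to $\cO[1/\Delta]^N$ form a torsor $\mathcal P\to T^\circ$ under $\Delta^m\cO^N\simeq\cO^N$. The tautological lift $x\in\cO(\mathcal P)[1/\Delta]^N$ identifies $\mathcal P[1/\Delta]$ with $T[1/\Delta]\times\A^N$. If $T[1/\Delta]\times\Sigma$ is closed in $\mathcal P$, we call its complement $O\subset\mathcal P$ a \emph{model}. Models are smooth and quasi-affine.

\begin{prop}\label{prop model}
A model $O$ is transitive over $K[z_1,\dots,z_r]$ for all $K$ and $r\geq0$.
\end{prop}
\begin{proof}
Choose $e\in T(k)$ at which the leading form of $\Delta$ is non-zero. Choose a polynomial $H\neq0$ vanishing on $\Sigma$, and $e'\in k^N$ at which its leading form is non-zero. Put $\mu=m\deg\Delta+1$. For $M\geq1$, let $\mathcal H_M$ parametrise the morphisms $(\beta,x):\A^1\to O$ whose expansions at $u=\infty$ are
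\[ \beta=eu^M+\text{lower terms},\qquad x=e'u^{\mu M}+\text{lower terms}. \]

The polynomial $p=\Delta(\beta)$ has leading coefficient in $k^\times$. So its zero scheme is finite over the space of all $\beta$, and the condition that $\beta$ lands in $T^\circ$ is open. Given such a $\beta$, the lifts $x$ to $\mathcal P$ with the prescribed leading term form a torsor under the vectors $p^mv$ with $v$ polynomial of degree less than $M$. Among these, landing in $O$ is an open condition, because $p^cH(x)$ is a polynomial with leading coefficient in $k^\times$ for $c\gg0$. Evaluating $\beta$ or $v$ at a point is affine linear and surjective. Hence the evaluation map $\A^1\times\mathcal H_M\to O$ is a composite of open immersions and affine bundles. By Lemmas \ref{lemma vb} and \ref{lemma funct},
\begin{equation}\label{eq curve}
h(a)\sim h(0)\quad\text{for all }h\in\mathcal H_M(A)\text{ and }a\in A.
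\end{equation}

Any two points of $O(K)$ are the values at $0$ and $1$ of some $h\in\mathcal H_3(K)$. Indeed, after interpolating we can still add a constant vector times $u(u-1)$ to $\beta$, and then to $v$. General choices avoid $T\setminus T^\circ$ and $\Sigma$, which have codimension at least $2$. This settles the case $r=0$.

Let $r\geq1$ and $\gamma\in O(K[z])$. Choose $h\in\mathcal H_3(K(z))$ with $h(0)=\gamma$, and lift both compatibly to a Jouanolou device. By \eqref{eq curve}, we have $h(\lambda)=\Phi(b(\lambda))\Phi(b(0))^{-1}\gamma$ with $b$ defined over $K(z)[\lambda]$. By Lemma \ref{lemma dilation}, there is a non-zero $f\in K[z]$ such that, for every $a\in fK[z]$, the point $h(a)$ lies in $O(K[z])$ and is equivalent to $\gamma$. Take $a$ of very large degree $D$. The two components of $h(a)$ then differ from $ea^3$ and $e'a^{3\mu}$ by terms of smaller total degree. After scaling $a$ and making a linear change of variables, $a$ is monic of degree $D$ in $u=z_r$. Then $h(a)$ belongs to $\mathcal H_{3D}(K[z_1,\dots,z_{r-1}])$. By \eqref{eq curve} it is equivalent to its value at $z_r=0$, and we conclude by induction.
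\end{proof}

\subsection{Extending maps across the boundary}

Until the end of \S\ref{sec loops}, $U$ is a smooth connected variety with an open subset $U'$ and an affine bundle $\rho:\A^N\setminus\Sigma\to U'$.

We first make the boundary a divisor. Let $J$ be a Jouanolou device of $U$, and let $g_0,\dots,g_b\in\cO(J)$ define the preimage of $U\setminus U'$, with $b\geq1$. Let $W$ be a Jouanolou device of $J\times\PP^b\times\A^1$. Let $\tau\in\cO(W)$ be the last coordinate, and let $Y\subset W$ be the Cartier divisor $\sum y_ig_i=0$. Then $W\setminus Y$ is affine and is an affine bundle over $U'$. So there is a morphism $\xi:W\setminus Y\to\A^N\setminus\Sigma$ over $U'$.

\begin{lemma}\label{lemma extend}
There is an integer $m\geq1$ with the following property. Let $A$ be a noetherian $k$-algebra, $p\in A$ a non-zero-divisor and $\hat A$ the $p$-adic completion. Let $w\in W(\hat A)$ pull $Y$ back to the divisor of $p$, and let $x\in A[1/p]^N$ satisfy $x\equiv\xi(w)\bmod p^m\hat A$. Then $x^{-1}(\Sigma)$ is closed in $\Spec A$, and $\rho\circ x$ extends to a morphism $\Spec A\setminus x^{-1}(\Sigma)\to U$ which agrees with the image of $w$ modulo $p^2$.
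\end{lemma}
\begin{proof}
Let the $H_j$ generate the ideal of $\Sigma$. Embed $U$ in a projective space, so that $\rho$ is given by polynomials $F_i$ with no common zero outside $\Sigma$. On $W\setminus Y$ we have relations $\sum a_jH_j(\xi)=1=\sum b_iF_i(\xi)$. Let $c$ bound the pole orders of $\xi$, $a_j$ and $b_i$ along $Y$. For $m$ large in terms of $c$ and the degrees, the values of $H_j$ and $F_i$ at $x$ and at $\xi(w)$ agree modulo $p^{c+2}$.

Hence $\sum a_j(w)H_j(x)\equiv1\bmod p$. Approximating the $a_j(w)$ in $A[1/p]$ gives an element of $1+pA$ which vanishes on $x^{-1}(\Sigma)$. This proves the first claim. The $F_i(\xi(w))$ generate an invertible submodule $\mathfrak a\simeq w^*\cO(1)$ of $\hat A[1/p]$, which contains $p^c$. The $F_i(x)$ are congruent to them modulo $p^2\mathfrak a$, and so also generate $\mathfrak a$. This proves the second claim.
\end{proof}

We fix $m$ and $c$ as above. It matters that they do not depend on the degrees chosen next.

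\subsection{Resultant charts}\label{sec charts}

Put $\nu=\dim W$ and embed $W$ in an affine space. Choose linear forms $\ell_1,\dots,\ell_{\nu-1}$ with no common zero on the boundary of $Y$ in the hyperplane at infinity. For $D,D'\geq2$, let $T$ be the affine space of tuples of polynomials $(\pi,\sigma)=(\pi_1,\dots,\pi_{\nu-1},\sigma)$ with
\[ \deg(\pi_i-\ell_i^D)<D,\qquad \deg\sigma\leq D'. \]
Let $\tilde W\subset W\times T$ be their universal zero locus. It is a trivial affine bundle over $W$, of the same dimension as $T$. Write $\psi:\tilde W\to T$ for the projection and $\tilde Y$ for the preimage of $Y$.

The schemes $Y_\pi=Y\cap\{\pi=0\}$ have no points at infinity. So they form a finite family over the space of all $\pi$, which is flat because its total space is Cohen--Macaulay. Let $\Delta\in\cO(T)$ be the norm of $\sigma$ on $Y_\pi$. Then $\tilde Y\to T$ is finite, and $\Delta$ generates the Fitting ideal of $\psi_*\cO_{\tilde Y}$. Let $T^\circ$ be the open set of points over which $\tilde Y$ has length at most one and $\psi$ is \'etale along $\tilde Y$. Its preimage $\tilde Y^\circ$ in $\tilde Y$ maps isomorphically to the divisor $\{\Delta=0\}$ of $T^\circ$. Thus $\psi$ identifies the formal completions along these divisors, and we write $\theta$ for the inverse.

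Let $w\in Y(K)$. A general $(\pi,\sigma)$ vanishing at $w$ has independent differentials at $w$. It has no other zero on $Y$, since each further point imposes $\nu>\dim Y$ conditions. Hence $\tilde Y^\circ$ is dense in every fibre of $\tilde Y\to Y$, and $T^\circ$ is big.

We now form $\mathcal P$ as in \S\ref{sec models} from the section $\xi\circ\theta \bmod\Delta^m$. Applying Lemma \ref{lemma extend} on affine open subsets of $\mathcal P$, we obtain a model $O$ and a morphism $\varphi:O\to U$ which extends $\rho\circ x$ and agrees with the image of $\theta$ modulo $\Delta^2$. We call $\varphi$ a \emph{chart}.

\begin{lemma}\label{lemma chart}
A chart is surjective on $K$-points, and it preserves equivalence over rings with trivial Picard group.
\end{lemma}
\begin{proof}
A $K$-point of $U$ lifts to $Y$, then to $\tilde Y^\circ$, and then to $O$. This gives the first claim.

For the second, cover $O$ by affine open subsets $O[1/h_i]$ and put $V=\{\sum z_ih_i=1\}\times\A^1$. This is a Jouanolou device of $O$ which becomes a trivial bundle over every affine $O$-scheme. Since $\tilde W\to U$ is smooth, $\varphi$ lifts on the $\Delta$-adic completion of $V$ to a map to $\tilde W$ which agrees with $\theta$ modulo $\Delta^2$. After inverting $\Delta$, this lift is a formal section of the vector bundle $V[1/\Delta]\times_{U'}(\tilde W\setminus\tilde Y)$ over $V[1/\Delta]$. A close algebraic approximation extends to a lift $V\to\tilde W$ of $\varphi$ which still agrees with $\theta$ modulo $\Delta^2$.

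This lift lands in the complement of $\tilde Y\setminus\tilde Y^\circ$. Let $W_1$ be a Jouanolou device of that complement, and let $V_1\to W_1$ and $Y_1\subset W_1$ be the pullbacks of $V$ and $\tilde Y^\circ$. As $Y_1$ is affine, its preimage $\{\Delta=0\}$ in $V_1$ is isomorphic to $Y_1\times\A^a$ for some $a$. Extending the $a$ coordinates to functions on $V_1$, we obtain $f:V_1\to W_1\times\A^a$ which is an isomorphism over $Y_1\times\A^a$.

Away from the divisors, $f$ is a morphism over $U'$. Its target is an affine bundle over $U'$, and its source maps to $U'$ by a composite of affine bundles and the open immersion which inverts $\Delta$. Their fibre product over $U'$, with the graph of $f$ as zero section, shows that $f$ is stably open there. By Proposition \ref{prop glue}, $f$ is stably open. Finally, $W_1\times\A^a\to U$ is a composite of affine bundles, an open immersion and a projective bundle, so Lemma \ref{lemma funct} applies.
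\end{proof}

\begin{lemma}\label{lemma lift}
Let $B$ be a noetherian local $k$-algebra. Let $\gamma\in W(B[u])$ satisfy $\tau\circ\gamma=u$ and pull $Y$ back to the divisor of a monic polynomial $p$. Then the image of $\gamma$ in $U(B[u])$ lifts to some chart.
\end{lemma}
\begin{proof}
The map $\gamma$ is a closed immersion $\A^1_B\to W_B$. Let $\mathfrak j$ be its ideal and put $\mathfrak a=\mathfrak j+I_Y$, so that $V(\mathfrak a)=\Spec B[u]/p$ is finite over $B$. Over this semi-local scheme, $\mathfrak j/\mathfrak a\mathfrak j$ is free. Let $r_1,\dots,r_{\nu-1}\in\mathfrak j$ lift a basis. Put $M=m+c+1$. Choose monic polynomials $q_i$ over $B$, of a common large degree, with $q_i(\ell_i)\in\mathfrak a$, and set
\[ \pi_i=q_i(\ell_i)^M+r_i. \]
By Nakayama's lemma, $(\pi)+I_Y=\mathfrak a$ near $V(\mathfrak a)$. So $V(\mathfrak a)$ is open and closed in $Y_\pi$. Choose a function $\eta\equiv1\bmod\mathfrak a^M$ which vanishes on the rest of $Y_\pi$, and set
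\[ \sigma_u=\eta\,(\tau-u)+1-\eta. \]
For suitable $D$ and $D'$, we obtain $\beta=(\pi,\sigma_u)\in T(B[u])$ with $\Delta(\beta)=\pm p$.

The zero scheme of $\sigma_u$ in $Y_\pi\times\A^1$ is the graph of $\tau$ on $V(\mathfrak a)$, which embeds in $\A^1_B$. Along it, the differentials of $\pi$ and $\sigma_u$ on $W$ are the $dr_i$ and $d\tau$, which form a basis. So $\beta$ lands in $T^\circ$. Moreover, $\gamma(u)$ solves $\pi=\sigma_u=0$ modulo $p^M$. As $\psi$ is \'etale there, $\gamma$ agrees with $\theta(\beta)$ modulo $p^M$, and therefore $\xi(\gamma)\equiv\xi(\theta(\beta))\bmod p^m$. Thus $(\beta,\xi(\gamma))$ is a point of $O(B[u])$. Its image under $\varphi$ agrees with that of $\gamma$ where $p\neq0$, and hence everywhere.
\end{proof}

\begin{prop}\label{prop poly}
The variety $U$ is transitive over $K[z_1,\dots,z_r]$ for all $K$ and $r\geq0$.
\end{prop}
\begin{proof}
The case $r=0$ follows from Proposition \ref{prop model} and Lemma \ref{lemma chart}. Let $r\geq1$ and $\gamma\in J(K[z])$. Over $K(z)$, some $\Phi(a)\gamma$ lies over $U'$. This is an open condition on $a$, so it holds for some $a\in k^l$. We may thus assume that $\gamma$ generically lies over $U'$. Choose $y\in\PP^b(k)$ with $p=\sum y_ig_i(\gamma)\neq0$. After a linear change of variables, $p$ is a scalar multiple of a monic polynomial in $u=z_r$. Lift $(\gamma,y,u)$ to $W$.

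By Lemma \ref{lemma lift}, the image of $\gamma$ in $U$ lifts to a chart locally on $\Spec K[z_1,\dots,z_{r-1}]$. By Propositions \ref{prop model} and \ref{prop CTO}, each such lift is equivalent to its value at $u=0$. By Lemmas \ref{lemma chart} and \ref{lemma Quillen}, so is $\gamma$. We conclude by induction on $r$.
\end{proof}

\subsection{Formal loops}\label{sec loops}

The ring $\mathbf T=K[z_1,\dots,z_r]\ls$ is the Tate algebra in $r$ variables over $K\ls$. The next proof is a Runge approximation argument on the unit polydisc. We refer to \cite[\S5.2]{BGR} for Weierstrass theory.

\begin{prop}\label{prop loops}
The variety $U$ is transitive over $\mathbf T$ for all $K$ and $r\geq0$.
\end{prop}
\begin{proof}
For $r=0$, the ring $\mathbf T$ is a field. Let $r\geq1$, and put $u=z_r$ and $A=K[z_1,\dots,z_{r-1}]\ls$. The ring $A$ is regular, so it is a filtered colimit of smooth $k$-algebras \cite{Popescu}. By Propositions \ref{prop poly} and \ref{prop CTO}, every point of $U(A[u])$ is equivalent to a point of $U(A)$. By induction, it suffices to show that, after a change of the variables $z_i$, a given $\gamma\in U(\mathbf T)$ is equivalent to a point of $U(A[u])$.

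As in the previous proof, we may assume that $\gamma$ lifts to $w\in W(\mathbf T)$ pulling $Y$ back to the divisor of some $p\neq0$. Put $x=\xi(w)\in p^{-c}\mathbf T^N$. In general linear coordinates on $\A^N$, the projection of $\Sigma$ to the first $N-1$ coordinates is finite, and there is a non-constant polynomial $H$ in these coordinates which vanishes on $\Sigma$ and has $H(x)\neq0$. (If $\Sigma=\emptyset$, ignore $H$.) Put $q=p^{c\deg H}H(x)\in\mathbf T$. After a change of variables, $p$ and $q$ are distinguished in $u$, and we may take $p\in A[u]$ to be a Weierstrass polynomial. By Weierstrass division,
\[ x=\chi+p^mv\quad\text{with }\chi\in p^{-c}A[u]^N,\ v\in\mathbf T^N. \]

Let $\mathbf v$ be $N$ new variables. Since $A[u]/p^j=\mathbf T/p^j$ for all $j$, Lemma \ref{lemma extend} applies to $\chi+p^m\mathbf v$ over $A[u,\mathbf v]$. We obtain an open subset $\Theta\subset\Spec A[u,\mathbf v]$, whose complement is $\{p\neq0,\ \chi+p^m\mathbf v\in\Sigma\}$, and a morphism $\varphi:\Theta\to U$ with $\varphi(v)=\gamma$. Let polynomials $h_i$ define the complement of $\Theta$. Then $\varphi$ lifts to a morphism from the affine scheme $\{\sum y_ih_i=1\}$ to $J$. Choose $y_i\in\mathbf T$ with $\sum y_ih_i(v)=1$. For $v'\in\mathbf T^N$ close to $v$, the element $\sum y_ih_i(v')$ is a unit close to $1$. So $v'\in\Theta(\mathbf T)$, and $\varphi(v')\sim\gamma$ by Lemma \ref{lemma Newton}(i). It remains to find such a $v'$ in $\Theta(A[u])$. If $\Sigma=\emptyset$, any polynomial approximation of $v$ will do.

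For the first $N-1$ coordinates of $v'$, take a polynomial approximation of those of $v$ and add $\epsilon u^Me$. Here $\epsilon\in K\ls^\times$ is small, $M$ is large, and the leading form of $H$ is non-zero at $e\in k^{N-1}$. Then $q'=p^{c\deg H}H(\chi+p^mv')$ lies in $A[u]$ and has invertible leading coefficient. It is close to $q$, hence distinguished. By Weierstrass preparation, $q'=q_1q_2$ in $A[u]$, where the zeros of $q_1$ have $|u|\leq1$ and those of $q_2$ have $|u|>1$.

The algebra $A[u]/q_2$ is finite over $A$, hence affinoid. By the maximum principle, on its spectrum $|u|$ is bounded below by a constant greater than $1$. There we also have $|p|\geq1$, and $\chi$ and the first $N-1$ coordinates of $\chi+p^mv'$ are bounded. For $v'_N$, take a polynomial approximation of $v_N$ and add $\epsilon u^{M'}$. As $M'\to\infty$, the last coordinate of $\chi+p^mv'$ tends to infinity uniformly on the zeros of $q_2$. Since $\Sigma$ is finite over the first $N-1$ coordinates, $v'$ maps these zeros into $\Theta$ for $M'\gg0$. It maps the zeros of $q_1$ into $\Theta$ because $v'\in\Theta(\mathbf T)$. It maps all other closed points of $\Spec A[u]$ into $\Theta$ because $H$ vanishes on $\Sigma$.
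\end{proof}

\begin{proof}[Proof of Theorem \ref{thm elem}]
By Propositions \ref{prop poly} and \ref{prop loops}, the variety $\PP(\mathcal V\oplus\cO)$ of Definition \ref{def lin} is transitive over the rings $K[z]$ and $K[z]\ls$. Points of $U$ lift to the section $\PP(\cO)$, on which $\cO(1)$ is trivial. So $U$ is transitive over these rings by Lemma \ref{lemma funct}, and Proposition \ref{prop CTO} applies.
\end{proof}

\section{The isotopy theorem and the non-abelian Hodge correspondence}

\subsection{Attaching a stratum}

In this subsection, $U\to\A^1$ is a stably constant family whose zero fibre has a linear parametrisation. All morphisms commute with $t$.

\begin{prop}\label{prop divisor}
Let $W$ be affine and let $(s,t):W\to\A^2$ be smooth. Suppose that $Y=\{s=0\}$ is stably constant, and that $W[1/s]$ is an affine bundle over $U\times\G_m$, with $s$ as the coordinate on $\G_m$. Then $W$ is stably constant.
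\end{prop}
\begin{proof}
After multiplying $W$ by an affine space, we have $Y=\Spec R[t]$ with $R$ smooth. As $Y$ is smooth over $\A^1$, the $s$-adic completion of $\cO(W)$ is isomorphic to $R[t][[s]]$ over $k[t][[s]]$. Put $V=W_0\times\A^1$, where $W_0$ is the fibre over $t=0$. Setting $t=0$ in this isomorphism identifies the completion of $\cO(V)$ with the same ring $R[t][[s]]$.

Pull back a constant Jouanolou device of $U$ to $W[1/s]$. By (F1) and (F2), after adding a trivial bundle we obtain an affine bundle
\[ q:P=J\times\G_m\times\A^1\longrightarrow W[1/s] \]
which commutes with $s$ and $t$, where $J$ is a Jouanolou device of the zero fibre of $U$. Choose a section $\zeta$ of $q$. Restricting $q$ and $\zeta$ to $t=0$ and multiplying by $\A^1$ gives an affine bundle $q_0:P\to V[1/s]$ with a section $\zeta_0$.

On the completions, $\pr_J\zeta$ is a point $\gamma\in J(R[t]\ls)$, and $\pr_J\zeta_0$ is its value $\gamma(0)$ at $t=0$. By Theorem \ref{thm elem}, we have $\gamma=\Phi(a)\gamma(0)$ for a family $\Phi$ and some $a\in R[t]\ls^l$. Approximate $a$ by $a'\in\cO(V[1/s])^l$ and define
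\[ f:V[1/s]\to W[1/s],\qquad f(v)=q\bigl(\pr_P\Phi(a'(v))\,\zeta_0(v)\bigr). \]
This is a stable isomorphism. Indeed,
\[ (x,y,z)\mapsto\bigl(\Phi(z+a'(q_0x))(x,y),\ z+a'(q_0x)\bigr) \]
is an automorphism of $P\times\A^m\times\A^l$, and this variety is an affine bundle over both $V[1/s]$ and $W[1/s]$.

For $a'$ close enough to $a$, the map $f^*$ agrees modulo $s$, on a finite set of generators of $\cO(W)$, with the inclusion $\cO(W)\to R[t][[s]]$. So $f$ extends to a morphism $V\to W$ which commutes with $s$ and is an isomorphism over $Y$. By Proposition \ref{prop glue}, it is a stable isomorphism over $\A^1$. Thus $W$ and the constant family $V$ have a common affine bundle, and we conclude by Lemma \ref{lemma any device}.
\end{proof}

\begin{prop}\label{prop codim}
Let $W\to\A^1$ be smooth and affine. Let $Z\subset W$ be closed, smooth over $\A^1$ and stably constant, with trivial conormal bundle of rank $c$. If $W\setminus Z$ is an affine bundle over $U$, then $W$ is stably constant.
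\end{prop}
\begin{proof}
We use induction on $c$. If $c=0$, then $W$ is the disjoint union of $Z$ and $W\setminus Z$. Let $c\geq1$ and let $I$ be the ideal of $Z$. Choose $f\in I$ which is part of a basis of $I/I^2$, and generators $g_1,\dots,g_b$ of $I^2$. On $W'=W\times\A^b$, put
\[ s=f+\sum y_ig_i. \]
The map $(s,t)$ is smooth: over $Z$ we have $ds=df$, and elsewhere some $g_i$ is non-zero. For the latter reason, $(W\setminus Z)\times\A^b$ is an affine bundle over $(W\setminus Z)\times\A^1$ via $s$. As $s$ vanishes on $Z\times\A^b$, it follows that $W'[1/s]$ is an affine bundle over $U\times\G_m$. It also follows that the complement of $Z\times\A^b$ in $Y=\{s=0\}$ is an affine bundle over $U$. The conormal bundle of $Z\times\A^b$ in $Y$ is pulled back from $I/(I^2,f)$, which is free of rank $c-1$. So $Y$ is stably constant by induction, and $W'$ is stably constant by Proposition \ref{prop divisor}.
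\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm isotopy}]
By (F1) and noetherian induction, we can partition each $F_j$ with $j\geq2$ into smooth locally closed pieces whose preimages have trivial conormal bundle in $X$. We order the pieces so that each is open in the complement of its predecessors. After this refinement, every $U_j\setminus U_{j-1}$ with $j\geq2$ has trivial conormal bundle. All the strata, and in particular $U_1$, are stably constant by Lemma \ref{lemma any device}. For $j\geq1$, the zero fibre of $U_j$ inherits the linear parametrisation of $X_0$. If $U_{j-1}$ is stably constant, then Proposition \ref{prop codim}, applied to a Jouanolou device of $U_j$, shows that $U_j$ is stably constant.
\end{proof}

Combining this with Lemma \ref{lemma BB}, we obtain a biregular counterpart of \cite[Theorem B.1]{HPL}.

\begin{cor}\label{cor semiproj}
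Let $X\to\A^1$ be a semi-projective family. If $X_0$ is connected and has a linear parametrisation with image in its open stratum, then $X$ is stably constant.
\end{cor}

We can now prove Theorem \ref{thm main}.

\begin{proof}[Proof of Theorem \ref{thm main}]
We apply Proposition \ref{prop param} and Corollary \ref{cor semiproj} over the field $k(S)$. They show that the generic fibre of $\det:\Hdg\to S$ is stably constant. By spreading out, the restriction of $\Hdg$ to some dense open subset of $S$ is stably constant over that subset. By the symmetries of \S\ref{sec moduli}, the same holds for all translates of this subset, and these cover $S$. So $\Hdg$ is stably constant by Lemma \ref{lemma local}, and Lemma \ref{lemma any device} gives the isomorphism. For the last statement, take $\mathcal W$ to be a torsor under a vector bundle and put $W=\mathcal W_0\times\A^N\simeq\mathcal W_1\times\A^N$.
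\end{proof}

The isomorphism of Theorem \ref{thm main} commutes with $\det$, as $S$ contains no rational curves. So the theorem also holds with fixed determinant.

\appendix
\section{Other semi-projective families}

If a semi-projective family with connected zero fibre has a finite set of $k$-points as fixed locus, then the open stratum of $X_0$ is an affine space. Corollary \ref{cor semiproj} then applies with $\mathcal V=0$ and $\Sigma=\emptyset$.

\begin{ex}\label{ex CM}
Consider tuples $(B_1,B_2,i,j)$ of two $n\times n$ matrices, a cyclic vector and a covector, with $[B_1,B_2]+ij=t\cdot\mathrm{Id}$. Their quotient by $\mathrm{GL}_n$ is a smooth family over $\A^1$. Its zero fibre is $\mathrm{Hilb}^n(\A^2)$ and its fibre over $1$ is the Calogero--Moser space $\mathcal C_n$ (see \cite{Nakajima,Wilson}). Let $\G_m$ scale $B_1$, $B_2$ and $j$ with weights $a$, $b$ and $a+b$, for general $a,b>0$. This action is semi-projective, and its fixed points are the monomial ideals. So the family is stably constant. As $\mathcal C_n$ is affine, it follows that $\mathcal C_n\times\A^N$ is an affine bundle over $\mathrm{Hilb}^n(\A^2)$ for $N\gg0$.
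\end{ex}

Some hypothesis on the open stratum is necessary in Corollary \ref{cor semiproj}.

\begin{ex}\label{ex counter}
Let $k$ be algebraically closed and let $A$ be an abelian surface. Let $\G_m$ act on $A\times\A^2$ by scaling the coordinates $(y,t)$. Blow up the curve $\{0\}\times\{y=0\}$, and then the strict transform of $\{0\}\times\{y=t\}$. Both centres are sections of $t$, so the result $X$ is a semi-projective family. By \cite[Theorem B.1]{HPL}, its fibres $X_0$ and $X_1$ have isomorphic motives.

Suppose that $P$ is an affine bundle over both. The two induced maps $P\to A$ have affine spaces as fibres over $A\setminus\{0\}$, so each is constant on the general fibres of the other. Hence they differ by a birational self-map of $A$, which is an automorphism and fixes the unique critical value $0$. The smooth locus of $X_0\to A$ meets the fibre over $0$ in $\A^1\setminus\{0\}$, and that of $X_1\to A$ meets it in $\A^1\setminus\{0,1\}$. These two curves would then have a common affine bundle. This is impossible, since their groups of units modulo constants have ranks $1$ and $2$.
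\end{ex}

\end{document}
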